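# A short proof that non-amenable groups have continuum many orbit inequivalent actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an elementary proof of Epstein's theorem that every countable non-amenable group has continuum many orbit inequivalent free ergodic probability measure preserving actions. The proof combines Kesten's criterion, polynomial interpolation and a counting argument. It uses no free groups, co-induction, relative property (T) or Gaussian actions, and it does not need the Gaboriau–Lyons theorem. A small variation shows that every countable non-amenable group has a free ergodic rigid action, which answers a question of Popa.

## 1. Introduction

We write *pmp* for probability measure preserving. Probability spaces are standard, and *free* means essentially free. Two pmp actions are *orbit equivalent* if some isomorphism of the measure spaces carries almost every orbit of the first onto an orbit of the second.

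**Theorem 1.** *Every countable non-amenable group $\Gamma$ has continuum many pairwise orbit inequivalent free ergodic pmp actions.*

The main theorem of Epstein [7, Theorem 1.1] is this statement under an additional hypothesis: the orbits of some free ergodic pmp action of $\Gamma$ contain those of a free pmp action of the free group $F_2$. Gaboriau and Lyons [9] proved that this hypothesis always holds. We prove Theorem 1 directly and never use the hypothesis.

**Previous proofs.** Theorem 1 was proved by Hjorth [11] for infinite groups with property (T), by Gaboriau and Popa [10] for non-abelian free groups, and by Ioana [13] for groups containing $F_2$. Epstein's proof extends Ioana's, and the resulting proof of Theorem 1 has five ingredients:

1. the Gaboriau–Lyons theorem;
2. co-induction of actions from a subequivalence relation;
3. relative property (T) of the pair $(\mathbb Z^2\rtimes F_2,\mathbb Z^2)$;
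4. continuum many irreducible representations of $F_2$ and their Gaussian actions;
5. a separability argument.

The later treatments and strengthenings that I know of [4, 12, 14] follow the same general scheme.

**What is new.** Our proof keeps only the separability argument. The first four ingredients are replaced by one explicit system of linear equations over a finite field and two short lemmas about it. The whole proof is Section 2. Besides Kesten's criterion, it uses only textbook facts about Haar measure, ergodic measures and Bernoulli shifts.

The idea is to store a sequence $t\in\{0,1\}^{\mathbb N}$ in an action using an error-correcting code. Each point carries an infinite stack of polynomials whose top coefficients spell $t$. Each polynomial can be recovered from the polynomials one level down at just over a quarter of the neighbouring points. So the bottom level, which takes only finitely many values, determines $t$ even after a fixed proportion of errors. Non-amenability is what makes such stacks exist.

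Section 3, which is not needed for Theorem 1, derives the following from the same construction.

**Theorem 2.** *Every countable non-amenable group $\Gamma$ acts by automorphisms on a countably infinite abelian group $A$ so that $(A\rtimes\Gamma,A)$ has relative property (T) and the dual action on $\widehat A$, with Haar measure, is free and ergodic. In particular, $\Gamma$ has a free ergodic action that is rigid in the sense of Popa.*

Popa asked which groups have free ergodic rigid actions [18, Problem 5.10.2]. Partial results appear in [3, 8, 15], and a weak form of rigidity for all non-amenable groups appears in [13, Theorem 4.3]. To my knowledge, Theorem 2 is new.

**Borrowed ideas.** The separability argument goes back to Connes [6] and is used here as in [10, 11, 13]. Our equations define a Tanner code [20] whose local codes are Reed–Solomon codes [19]. That non-amenability lets a finite alphabet store extra information is familiar from the Ornstein–Weiss example [17] and Bartholdi's linear cellular automata [1], which suggested the construction. The count in Lemma 4 is a mass transport argument, as in [2].

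## 2. Proof of Theorem 1

Let $\mathbb N=\{0,1,2,\dots\}$, and let $\lambda$ be the left regular representation of $\Gamma$. Kesten's criterion [16] says that a non-amenable group has a finite symmetric subset $S$ with $\|\sum_{s\in S}\lambda(s)\|<|S|$.

List the $d=|S|^m$ products of $m$ elements of $S$, with repetitions, as $s_1,\dots,s_d$. The list is symmetric: $s_1^{-1},\dots,s_d^{-1}$ is a rearrangement of it. Fix $m$ so large that
$$
T=\sum_{i=1}^d\lambda(s_i)=\Big(\sum_{s\in S}\lambda(s)\Big)^m
\qquad\text{satisfies}\qquad \|T\|\le d/8 .
$$
Put $r=\lfloor d/4\rfloor$ and fix a prime $p>2d$. Let $P$ be the finite additive group of polynomials in $\mathbb F_p[u]$ of degree at most $r$. For $f\in P$, let $\operatorname{top}(f)$ be the coefficient of $u^r$, which may be zero.

Let $Z$ be the compact group of all $z=(z_{g,j})\in P^{\Gamma\times\mathbb N}$ such that
$$
z_{g,j+1}(i)=z_{s_ig,\,j}(-i)\qquad(g\in\Gamma,\ j\in\mathbb N,\ 1\le i\le d). \tag{1}
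$$
Here the polynomials are evaluated at $\pm1,\dots,\pm d$, which are $2d$ distinct elements of $\mathbb F_p$. The group $\Gamma$ acts on $Z$ by the continuous automorphisms $(\gamma z)_{g,j}=z_{g\gamma,j}$.

### The top coefficients can be prescribed

**Lemma 3.** *For every $\tau\colon\Gamma\times\mathbb N\to\mathbb F_p$ there is $z\in Z$ with $\operatorname{top}(z_v)=\tau(v)$ for all $v\in\Gamma\times\mathbb N$.*

*Proof.* Regard each equation (1) as an edge joining the vertices $(g,j+1)$ and $(s_ig,j)$. Parallel edges are allowed. Different edges at a vertex $v$ involve the values of $z_v$ at different points of $\mathbb F_p$.

By compactness, it suffices to show that for each finite $F\subset\Gamma\times\mathbb N$ we can choose $(z_v)_{v\in F}$, with the given top coefficients, satisfying the equations of all edges inside $F$. We use induction on $|F|$, the empty case being trivial.

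Put $F_j=\{g:(g,j)\in F\}$. The number of edges inside $F$ is
$$
\sum_j\langle T1_{F_{j+1}},1_{F_j}\rangle
\le\|T\|\sum_j\sqrt{|F_{j+1}|\,|F_j|}
\le\|T\|\,|F|\le\frac d8\,|F|. \tag{2}
$$
The average degree in $F$ is therefore at most $d/4$, so some $v\in F$ lies on at most $r$ of these edges.

Choose a solution on $F\setminus\{v\}$. The remaining equations prescribe the values of $z_v$ at no more than $r$ distinct points. By Lagrange interpolation, they are satisfied by $\tau(v)u^r$ plus a suitable polynomial of degree less than $r$. ∎

### Different sequences are far apart

Let $t\in\{0,1\}^{\mathbb N}$. A *$t$-labelling* of a pmp action $\alpha$ of $\Gamma$ on $(X,\mu)$ is a sequence of measurable maps $f_j\colon X\to P$, $j\in\mathbb N$, such that for almost every $x$ and all $i,j$,
$$
\operatorname{top}(f_j(x))=t_j,\qquad
f_{j+1}(x)(i)=f_j(\alpha(s_i)x)(-i).
$$

**Lemma 4.** *Let $\alpha,\alpha'$ be pmp actions of $\Gamma$ on the same space $(X,\mu)$, with a $t$-labelling $(f_j)$ and a $t'$-labelling $(f'_j)$ respectively. If $t\ne t'$, then the set*
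$$
D=\{x: f_0(x)\ne f'_0(x),\ \text{ or }\ \alpha(s_i)x\ne\alpha'(s_i)x\text{ for some }i\}
$$
*has measure at least $1/4$.*

*Proof.* Write $sx$ for $\alpha(s)x$, and ignore null sets. Define
$$
\ell(x)=\min\{j:f_j(x)\ne f'_j(x)\},\qquad
c(x)=\#\{i:\ell(s_ix)\ge\ell(x)\}.
$$
The function $\ell$ is finite because $t\neq t'$. Since $\mu$ is invariant, each $s\in\Gamma$ satisfies
$$
\begin{aligned}
&\mu\{\ell(sx)\ge\ell(x)\}+\mu\{\ell(s^{-1}x)\ge\ell(x)\}\\
&\qquad=\mu\{\ell(sx)\ge\ell(x)\}+\mu\{\ell(x)\ge\ell(sx)\}\ \ge\ 1 .
\end{aligned} \tag{3}
$$
Summing over the symmetric list $s_1,\dots,s_d$ gives $\int c\,\mathrm d\mu\ge d/2$.

Now let $x\notin D$. Then $\ell(x)=j+1$ for some $j\ge0$. If $\ell(s_ix)\ge\ell(x)$, then $f_j$ and $f'_j$ agree at the point $s_ix=\alpha'(s_i)x$, so
$$
f_{j+1}(x)(i)=f_j(s_ix)(-i)=f'_j(\alpha'(s_i)x)(-i)=f'_{j+1}(x)(i).
$$
Thus every $i$ counted by $c(x)$ is a root of $f_{j+1}(x)-f'_{j+1}(x)$, a nonzero polynomial of degree at most $r$. Hence $c\le r\le d/4$ outside $D$. Since $c\le d$ everywhere,
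$$
\frac d2\le\int c\,\mathrm d\mu\le\frac d4+d\cdot\mu(D). \qquad ∎
$$

### Conclusion

*The actions.* For $t\in\{0,1\}^{\mathbb N}$, let
$$
Z_t=\{z\in Z:\operatorname{top}(z_{g,j})=t_j\text{ for all }g,j\}.
$$
This set is $\Gamma$-invariant, and it is nonempty by Lemma 3. It is therefore a coset of the compact group $Z_{\mathbf 0}$, where $\mathbf 0$ is the zero sequence. Translated Haar measure is the unique probability measure on $Z_t$ invariant under translations by $Z_{\mathbf 0}$. As $\Gamma$ acts by automorphisms preserving $Z_{\mathbf 0}$ and $Z_t$, this measure is $\Gamma$-invariant. By the Krein–Milman theorem, $Z_t$ then carries an ergodic $\Gamma$-invariant probability measure $\nu_t$.

Let $\alpha_t$ be the product of $\Gamma\curvearrowright(Z_t,\nu_t)$ with the Bernoulli shift on $[0,1]^\Gamma$. The Bernoulli shift is free and mixing, so $\alpha_t$ is free and ergodic. By (1), the maps $f^t_j(z,\omega)=z_{e,j}$ form a $t$-labelling of $\alpha_t$.

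*Separability.* Fix a free pmp action $\beta$ of $\Gamma$ on $(X,\mu)$. Let $I$ be the set of $t$ for which $\alpha_t$ is orbit equivalent to $\beta$. We show that $I$ is countable.

For $t\in I$, transport $\alpha_t$ and its labelling to $X$ by an orbit equivalence. For almost every $x$ there are unique elements $g^t_i(x)\in\Gamma$ with $\alpha_t(s_i)x=\beta(g_i^t(x))x$. This gives a measurable map into a countable set,
$$
w_t=(f^t_0,g^t_1,\dots,g^t_d)\colon X\to P\times\Gamma^d .
$$
By Lemma 4, $\mu\{w_t\ne w_{t'}\}\ge1/4$ for distinct $t,t'\in I$.

The space of measurable maps from $X$ to a countable set is separable for the distance $\mu\{w\ne w'\}$. Indeed, the finitely-valued maps whose fibres lie in a fixed countable generating algebra form a countable dense subset. Hence $I$ is countable.

So each orbit equivalence class contains $\alpha_t$ for only countably many $t$. There are continuum many $t$, so the actions $\alpha_t$ fall into continuum many classes. This proves Theorem 1. ∎

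## 3. A by-product: rigid actions

A pair of countable groups $(G,H)$ with $H\le G$ has *relative property (T)* if every unitary representation of $G$ with almost invariant vectors has a nonzero $H$-invariant vector. A pmp action $\Gamma\curvearrowright X$ is *rigid* if the inclusion $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$ has relative property (T) in the sense of [18].

If $A$ is abelian and $(A\rtimes\Gamma,A)$ has relative property (T), then $\Gamma\curvearrowright\widehat A$ is rigid [18, Proposition 5.1]. So only the first assertion of Theorem 2 needs proof.

**Step 1: more equations.** In Section 2, take $m$ so large that $\|T\|+1\le d/8$, and take $p>3d$. Put $q=r+1$, so that $q\le d$. View $\mathbb N$ as a tree rooted at $0$, in which the children of $j$ are $qj+1,\dots,qj+q$. Let $h_0,h_1,\dots$ list every element of $\Gamma$ infinitely often.

Let $Y\le Z$ be the closed $\Gamma$-invariant subgroup defined by the additional equations
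$$
z_{h_ng,\;j}(d+a)=z_{h_{n+1}g,\;qj+a}(0)
\qquad(g\in\Gamma,\ j\in\mathbb N,\ 1\le a\le q), \tag{4}
$$
where $n$ is the depth of $j$ in the tree.

Each vertex occurs on the right side of at most one equation (4). So these equations add at most $|F|$ edges inside a finite set $F$, and by (2) the total is at most $(\|T\|+1)|F|\le d|F|/8$. There are no loops, and different edges at a vertex still use different evaluation points. The proof of Lemma 3 therefore applies unchanged with $Y$ in place of $Z$.

**Step 2: every nonzero $z\in Y$ has $z_{e,k}\ne0$ for some $k$.** Write a nonzero coordinate of $z$ as $z_{h_ng,j}$, where $n$ is the depth of $j$. This polynomial cannot vanish at all $r+1$ points $d+1,\dots,d+q$. By (4), $z_{h_{n+1}g,k}\ne0$ for some child $k$ of $j$.

Iterating, for every $n'\ge n$ there is $k$ of depth $n'$ with $z_{h_{n'}g,k}\ne0$. Now choose $n'\ge n$ with $h_{n'}=g^{-1}$.

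**Step 3: relative property (T).** By Step 2 we can define, on $Y\setminus\{0\}$,
$$
\ell(z)=\min\{j:z_{e,j}\ne0\},\qquad c(z)=\#\{i:\ell(s_iz)\ge\ell(z)\}.
$$
If $\ell(z)=j+1$, then (1) shows that each $i$ counted by $c(z)$ is a root of $z_{e,j+1}\neq0$. So $c(z)\le r$ whenever $z_{e,0}=0$.

Let $M=\widehat Y$, a countable $\mathbb F_p[\Gamma]$-module. Suppose a unitary representation $\pi$ of $M\rtimes\Gamma$ has a sequence of almost invariant unit vectors $\xi_n$ but no nonzero $M$-invariant vector. We use the standard spectral measure argument (cf. [5]).

Let $E$ be the projection-valued measure of $\pi|_M$ on $Y$. It satisfies $E(\{0\})=0$ and $\pi(\gamma)E(B)\pi(\gamma)^{-1}=E(\gamma B)$. Thus $\mu_n=\langle E(\cdot)\xi_n,\xi_n\rangle$ is a probability measure on $Y\setminus\{0\}$, and for each $\gamma\in\Gamma$,
$$
\sup_B|\mu_n(\gamma B)-\mu_n(B)|\le2\|\pi(\gamma)\xi_n-\xi_n\|\to0 .
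$$
So (3) holds for $\mu_n$ up to an error $o(1)$.

Also $\int\chi\,\mathrm d\mu_n=\langle\pi(\chi)\xi_n,\xi_n\rangle\to1$ for every $\chi\in M$. Averaging over the finitely many characters of the coordinate $z_{e,0}$ gives $\mu_n\{z_{e,0}=0\}\to1$. Therefore
$$
\frac d2-o(1)\le\int c\,\mathrm d\mu_n\le r+o(1),
$$
which contradicts $r\le d/4$. Hence $(M\rtimes\Gamma,M)$ has relative property (T).

**Step 4: freeness and ergodicity.** By Lemma 3 for $Y$, the equivariant homomorphism $z\mapsto(\operatorname{top}(z_{g,0}))_{g\in\Gamma}$ maps $Y$ onto $\mathbb F_p^\Gamma$. Dually, $M$ contains a submodule $L\cong\mathbb F_p[\Gamma]$.

By Zorn's lemma, choose a submodule $K\le M$ maximal subject to $K\cap L=0$, and put $A=M/K$. Relative property (T) passes to the quotient pair $(A\rtimes\Gamma,A)$.

Since $L$ embeds in $A$, the group $A$ is infinite and $\Gamma\curvearrowright\widehat A$ factors onto the Bernoulli shift on $\mathbb F_p^\Gamma$. The action is therefore free.

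By maximality of $K$, every nonzero submodule of $A$ contains a nonzero element of $L$. Such an element has an infinite orbit, so $A$ has no nonzero finite submodule. A finite orbit spans a finite submodule, so every nonzero element of $A$ has an infinite orbit. The Fourier coefficients of an invariant function in $L^2(\widehat A)$ are square summable and constant on orbits, so the function is constant. Thus the action is ergodic, which proves Theorem 2. ∎
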